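\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\renewcommand{\H}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ua}{u^{\mathrm{app}}}
\newcommand{\ea}{\eta^{\mathrm{app}}}
\newcommand{\tom}{\tilde\omega}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}

\begin{document}

\title{Failure of small data global bounds for two-dimensional deep gravity-capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

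\begin{abstract}
Small localized two-dimensional water waves obey global bounds when gravity or surface tension acts alone. It has been an open question whether the same is true when both are present. By trapping a capillary wave packet on an accelerating crest of a long gravity wave, we show that the answer is negative in the usual weighted spaces. For every large $s$, there are arbitrarily small, compactly supported data whose solutions reach size $t^{cs}$ in $\H^s$. It follows that a generic solution in $\H^s$ either breaks down in finite time or grows polynomially along a sequence of times.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
This article concerns the long time behavior of two-dimensional water waves of infinite depth, under the action of both gravity and surface tension.

We first recall the equations. At time $t$ the fluid fills the domain $\Omega_t=\{y<\eta(t,x)\}$, where $x\in\R$. Its velocity $\mathbf u$ and pressure $p$ satisfy
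\[
\mathbf u_t+\mathbf u\cdot\nabla\mathbf u=-\nabla p-g\mathbf e_2,\qquad \operatorname{div}\mathbf u=\operatorname{curl}\mathbf u=0\qquad\text{in }\Omega_t .
\]
The surface moves with the fluid, and the pressure on it is $-\sigma$ times its curvature. Let $\psi$ be the trace of the velocity potential on the surface, and let $G(\eta)$ be the Dirichlet-Neumann operator. In the formulation of Zakharov \cite{Z} and Craig-Sulem \cite{CS}, the pair $u=(\eta,\psi)$ solves
\begin{equation}\label{e:WW}
\left\{
\begin{aligned}
&\eta_t=G(\eta)\psi,\\
&\psi_t=-g\eta+\sigma\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .
\end{aligned}
\right.
\end{equation}
Unless stated otherwise, $g>0$ and $\sigma>0$.

\subsection{Water waves in Sobolev and weighted spaces}
We write $D=-i\partial_x$ and $\hat f(\xi)=\int e^{-ix\xi}f\,dx$. The phase space is $\H^s=H^{s+\frac12}\times H^s$. We measure growth with
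\[
\|u\|_s:=\|\eta\|_{H^{s+\frac12}}+\||D|^{\frac12}\psi\|_{H^{s-\frac12}},
\]
a quantity that stays bounded under the linear flow. We use the local theory of Alazard-Burq-Zuily \cite{ABZ}; see also \cite{dPN} for blow-up criteria.

\begin{theorem}[\cite{ABZ,dPN}]\label{t:Local}
Let $s>\frac52$. Every $u_0\in\H^s$ gives rise to a unique maximal solution $u\in C([0,T^*);\H^s)$ of \eqref{e:WW}. If $T^*<\infty$, then $u$ is unbounded in $\H^s$.
\end{theorem}

The bound $\|G(\eta)\psi\|_{H^{s-1}}\le C(\|\eta\|_{H^{s+1/2}})\|\psi_x\|_{H^{s-1}}$ of \cite[Section 2]{ABZ} shows that $\|u\|_s$ controls $\|\psi_t\|_{L^2}$. Hence $\|u\|_s$ is also unbounded when $T^*<\infty$.

Global results use localized data. For an integer $m\ge1$ and $0<\beta<\frac12$, define
\begin{equation}\label{XNorm}
\|\eta\|_{X^s}:=\sum_{j=0}^m\big\||D|^{\beta-\frac12}\langle D\rangle^{s+1-\beta}(x\partial_x)^j\eta\big\|_{L^2}.
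\end{equation}
This norm controls $\|(x\partial_x)^j\eta\|_{H^{s+1/2}}$ for $j\le m$. By the Sobolev inequality on dyadic intervals in $\xi$, it also controls $\sup_\xi|\xi|^\beta\langle\xi\rangle^{s+1-\beta}|\hat\eta(\xi)|$.

\subsection{Some historical results on 2D gravity-capillary waves}
The regularity needed for local well-posedness has been lowered several times after \cite{ABZ}, in particular by Nguyen \cite{N} and by Wan \cite{Wan}. The last paper records global well-posedness of \eqref{e:WW} as an open question, and that question is our starting point.

The small data problem is understood when only one restoring force is present. For $\sigma=0$, Wu \cite{Wu} proved almost global existence. Global solutions were then obtained by Ionescu-Pusateri \cite{IP1}, Alazard-Delort \cite{AD}, Ifrim-Tataru \cite{IT1} and Wang \cite{Wang}. For $g=0$, global solutions were obtained by Ifrim-Tataru \cite{IT2} and Ionescu-Pusateri \cite{IP2}. In each of these works, the highest Sobolev norm is allowed to grow only like a small power of $t$. For example, \cite{IP1} assumes that the data are of size $\epsilon$ in a Sobolev norm, in a norm with one vector field $x\partial_x$, and in a Fourier norm with low frequency weight $|\xi|^{1/100}$. The conclusion includes a bound
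\begin{equation}\label{GlobalBound}
\|u(t)\|_s\lesssim \epsilon\,(1+t)^{p_0},\qquad p_0\ll1 .
\end{equation}
For a fluid at rest, these hypotheses follow from smallness in \eqref{XNorm} with $m=1$, $\beta=\frac1{100}$ and a few extra derivatives. In three dimensions, Deng-Ionescu-Pausader-Pusateri \cite{DIPP} proved a global result of the same kind with both forces present.

In two dimensions with $g,\sigma>0$, the dispersion relation has an inflection point, and there are three-wave resonances. These resonances are analyzed at the kinetic level in \cite{DIP}. For periodic waves, Berti-Delort \cite{BD} proved almost global existence for almost all parameters, and Berti-Feola-Franzoi \cite{BFF} proved a quadratic lifespan. On the line, no global bound was known, and no counterexample either.

On tori, growth of Sobolev norms is an expected phenomenon; see \cite{CKSTT}. Maspero-Murgante \cite{MM} produced it in a quasilinear model by means of an effective transport operator. Langella-Maspero-Murgante-Terracina \cite{LMMT} did so for gravity waves with constant vorticity. For small localized data on the line one expects the opposite, because waves of different frequencies move apart.

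\subsection{The main results}
Our first theorem shows that \eqref{GlobalBound} is false for \eqref{e:WW}.

\begin{theorem}\label{t:Main}
Let $g,\sigma>0$, $m\ge1$ and $0<\beta<\frac12$. There exist $c>0$ and $s_0$ with the following property. For every $s\ge s_0$ and every sufficiently small $\eps>0$, there are $\eta_0\in C_c^\infty(\R)$ and a time $t_*\le\eps^{-5}$ such that:
\begin{enumerate}
\item The data are small and localized:
\[
\|\eta_0\|_{X^{(1+c)s}}\le\eps^c .
\]
\item The solution of \eqref{e:WW} with data $(\eta_0,0)$ exists on $[0,t_*]$, and
\[
\|u(t_*)\|_s\ge\eps^{-cs}.
\]
\end{enumerate}
\end{theorem}

The constant $c$ does not depend on $s$. Thus no estimate $\|u(t)\|_s\le M\langle t\rangle^p$ with $p<cs/5$ can hold on a ball around the origin of $X^{(1+c)s}$, however small the ball is. In particular, every fixed power of $t$ fails once $s$ is large, even if a loss of $cs$ derivatives is allowed. Any positive amount of surface tension therefore destroys the high order bounds known for gravity waves.

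Our second theorem concerns individual solutions, and it has no smallness assumption.

\begin{theorem}\label{t:Generic}
Let $g,\sigma>0$, and let $c$ and $s_0$ be given by Theorem \ref{t:Main} for some choice of $m$ and $\beta$. For $s\ge s_0$ there is a dense $G_\delta$ subset of $\H^s$ such that, for all data in this set, either $T^*<\infty$ or
\[
\limsup_{t\to\infty}\,t^{-cs/6}\|u(t)\|_s=\infty .
\]
\end{theorem}

Both alternatives make $\|u\|_s$ unbounded. Hence no solution with bounded norm, such as a solitary wave, is Lyapunov stable in $\H^s$.

We point out what is not proved here.
\begin{itemize}
\item We do not show that a singularity forms, and we do not decide between the two alternatives in Theorem \ref{t:Generic}. Global existence for small data remains open. Any proof of it in these spaces must accommodate growth of order $t^{cs/5}$.
\item The condition $\beta>0$ is used in an essential way. We say nothing about data with $\|\hat\eta_0\|_{L^\infty}$ small.
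\item The number $m$ is fixed before $s$, and $s_0$ is large. We have not tried to optimize $c$ or $s_0$.
\end{itemize}

The mechanism is as follows; take $g=\sigma=1$. A gravity wave of frequency $\kappa\ll1$ has phase velocity close to $\kappa^{-1/2}$. A capillary wave of frequency $k\gg1$ has group velocity close to $\frac32k^{1/2}$. When these velocities agree, the short wave sees the horizontal velocity $V$ of the long wave as a slowly changing potential, and it can be trapped in one of the wells.

A localized disturbance spreads into a train whose crests follow parabolas $x=\mathrm{const}\cdot t^2$. A trapped packet must therefore accelerate, and its frequency increases like $t^2$. The ray equation $\dot k=-kV_x$ shows that a strain $V_x=-2/t$ is enough for this. Linear waves decay only like $t^{-1/2}$, so an arbitrarily small disturbance can supply such a strain at late times.

The resonance between long and short waves goes back to Benney \cite{B}. Blocking and trapping of short waves by long waves were studied at the level of rays by Phillips \cite{Ph} and Ramamonjiarisoa \cite{Ra}. Accelerating a trapped particle by moving its well is the principle of phase stability in accelerator physics \cite{Mc}. Our packet is a Gaussian beam in the spirit of \cite{Ral}. The Baire category route to unbounded orbits appears in \cite{H,GG}.

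\subsection{The organization of the article}
In Section \ref{s:Long} we construct the long wave, as an approximate solution of arbitrarily high order, and we describe it near one crest.

Section \ref{s:Linear} treats the equation for a perturbation of the long wave. We measure the perturbation by its wave action. The resonant terms conserve this quantity exactly, and the other terms are removed by a normal form.

The trapped packet is constructed in Section \ref{s:Beam}, and the two theorems are proved in Section \ref{s:Proof}. There we argue by contradiction. The assumed bound on $\|u\|_s$ controls the very high frequencies, so no quasilinear energy estimate is needed. Appendix \ref{s:Appendix} contains facts on the Dirichlet-Neumann operator and two linear estimates.

\section{Bounds for the long wave}\label{s:Long}
We first fix the scaling and the parameters. We then study a linear long wave, and correct it to high order with the help of a normal form.

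\subsection{Scaling and parameters}
By a change of units we take $g=\sigma=1$. The norm \eqref{XNorm} increases when $\beta$ decreases, so we may assume $\beta\le\frac14$. Given $u=(\eta,\psi)$, set
\begin{equation}\label{Scaling}
u^\eps(t,x)=(\eta^\eps,\psi^\eps)(t,x):=\big(\eps^{-1}\eta,\ \eps^{-\frac32}\psi\big)(\eps^{\frac12}t,\eps x).
\end{equation}
Then $u^\eps$ solves \eqref{e:WW} with $g=\sigma=1$ exactly when $u$ solves it with $g=1$ and $\sigma=\eps^2$. We work with the latter system, which we write as
\[
u_t=F(u)=\sum_{j\ge1}F_j(u,\dots,u).
\]
Here $F_j$ is symmetric and $j$-linear; see Lemma \ref{t:DN}. The dispersion relation is
\[
\omega(\xi)=(|\xi|+\eps^2|\xi|^3)^{\frac12}.
\]
Our parameters are
\begin{equation}\label{Parameters}
h=\eps^{\frac\beta2},\qquad T=h^2\eps^{-4},\qquad\theta=T^{-\frac12}=\frac{\eps^2}h,\qquad\rho=\eps^{-\gamma},\qquad I=[0,\rho T].
\end{equation}
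Note that $h\ge\eps^{1/8}$. We choose $\gamma>0$ depending on $m$ and $\beta$, then $s_0$, then $s\ge s_0$ and $K=\lceil8s\rceil$, and finally $\eps$.

Exponents denoted by $C$ depend only on $m$. Implicit constants in $\lesssim$ may depend on everything except $\eps$. We write
\[
A\lessapprox B\quad\text{if}\quad A\lesssim\rho^CB .
\]
The number $\gamma$ is taken so small that each of the finitely many factors $\rho^C$ below is at most $h^{-1/4}$. In particular, $\rho T\le\eps^{-4}$ and $\rho^7\theta\le\eps$.

We call a function \emph{band-limited} if its Fourier transform is supported in an interval $[-L,L]$, with $L$ depending only on $K$. We write $\|\cdot\|$ for the $L^2$ norm and for the operator norm on $L^2$, and
\[
|u|_p:=\|\eta\|_{L^p}+\||D|^{\frac12}\psi\|_{L^p}.
\]
Finally, $\chi$ is a smooth even function with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

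\subsection{The linear long wave}
Define $\eta^\flat$ by
\[
\widehat{\eta^\flat}(\xi)=\sqrt{8\pi}\,\theta\,\xi^{-2}\big(\chi(\xi/2)-\chi(4\rho^2\xi)\big).
\]
The cutoff equals $1$ for $\frac12\rho^{-2}\le|\xi|\le2$, and it vanishes unless $\frac14\rho^{-2}\le|\xi|\le4$. Let $u_1=(\eta_1,\psi_1)$ be the linear solution with data $(\eta^\flat,0)$, so that
\[
\hat\eta_1=\cos(t\omega)\,\widehat{\eta^\flat},\qquad\hat\psi_1=-\frac\omega{|\xi|}\sin(t\omega)\,\widehat{\eta^\flat}.
\]
We also set $V_1=\partial_x\psi_1$, $a_1=|D|\partial_t\psi_1$, $\tau=t/T$ and $\varphi=5\pi/6$.

\begin{lemma}\label{t:LinearWave}
\begin{enumerate}
\item For $2\le p\le\infty$,
\begin{equation}\label{Decay}
|u_1(t)|_p\lesssim\rho^3\theta\langle t\rangle^{\frac1p-\frac12},\qquad\|\partial_xV_1(t)\|_{L^\infty}\lesssim\theta t^{-\frac12}.
\end{equation}
Moreover, $\eta_1,V_1,a_1$ and their $x$-derivatives are bounded in $L^\infty$ by a constant times $\fp(t):=\rho^3\theta\langle t\rangle^{-1/2}$.
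\item There is a curve $x_c(t)$, $t\in[T,\rho T]$, with $|x_c|\lesssim\rho^2T$ and
\begin{equation}\label{Crest}
\dot x_c=\tau\,(1+O(\eps^2)),\qquad\ddot x_c=T^{-1}(1+O(\eps^2)),
\end{equation}
such that
\begin{equation}\label{CrestProfile}
\Big\|V_1(t,x_c+y)-\frac{4\tau}T\cos(\tau^{-2}y+\varphi)\Big\|_{C^1(|y|\le1)}\lessapprox\frac{\eps^2}T .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
On a dyadic interval $|\xi|\approx\lambda\lesssim1$ we have $|\omega''|\approx\lambda^{-3/2}$. By van der Corput's lemma, a smooth amplitude of size $A$ on this interval contributes $O(A\min\{\lambda,\lambda^{3/4}t^{-1/2}\})$ in $L^\infty$. It contributes $O(A\lambda^{1/2})$ in $L^2$.

For $u_1$ we have $A=\theta\lambda^{-2}$ with $\lambda\gtrsim\rho^{-2}$. Summation and interpolation give the first bound in \eqref{Decay}. For $\partial_xV_1$ we have $A=\theta\lambda^{-1/2}$. The resulting terms $\theta\lambda^{1/4}t^{-1/2}$ are summable with no loss in $\rho$. The functions $V_1$ and $a_1$ come from $(\eta_1,|D|^{1/2}\psi_1)$ by multipliers with integrable kernels. This proves (1).

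For (2) we use the formula
\[
V_1(t,x)=\frac1{2\pi}\operatorname{Re}\int_0^\infty\omega\,\widehat{\eta^\flat}\,\big(e^{i(x\xi-t\omega)}-e^{i(x\xi+t\omega)}\big)\,d\xi .
\]
Choose $\phi_0=T/2+O(1)$ with $\frac\pi4-\phi_0\in\varphi+2\pi\mathbb Z$. On $(0,4]$ we have $\omega-\xi\omega'=\frac12\xi^{1/2}(1+O(\eps^2))$, and the error keeps its size under $\xi\partial_\xi$. Since $T^{-1}\le\eps^2$, the equation
\[
t\big(\omega(\kappa)-\kappa\omega'(\kappa)\big)=\phi_0
\]
defines a function $\kappa(t)=\tau^{-2}(1+O(\eps^2))$, whose error keeps its size under $t\partial_t$. Put $x_c=t\omega'(\kappa)$. Differentiating $\kappa x_c-t\omega(\kappa)=-\phi_0$ gives $\dot x_c=\omega(\kappa)/\kappa$, and \eqref{Crest} follows.

Now take $x=x_c+y$, and regard $e^{iy\xi}$ as part of the amplitude. The second phase has no critical point. The first has the single critical point $\xi=\kappa$, at which the cutoff equals $1$. Its critical value is $-\phi_0$, and its second derivative is $-t\omega''(\kappa)>0$. By stationary phase,
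\[
V_1(t,x_c+y)=\frac{\omega(\kappa)\widehat{\eta^\flat}(\kappa)}{\sqrt{2\pi t|\omega''(\kappa)|}}\cos(\kappa y+\varphi)+O(\rho^C\theta t^{-\frac32})
\]
in $C^1(|y|\le1)$. The coefficient is $4\theta\kappa^{-3/4}t^{-1/2}(1+O(\eps^2))=4\tau T^{-1}(1+O(\eps^2))$. This gives \eqref{CrestProfile}.
\end{proof}

\subsection{Computation of the normal form}
Long waves have no three-wave resonances among themselves. As for pure gravity waves \cite{AD,IP1}, the quadratic terms can therefore be removed.

\begin{lemma}\label{t:NormalForm}
There is a symmetric bilinear map $N$ on band-limited pairs such that
\begin{equation}\label{Homological}
2N(u,F_1u)-F_1N(u,u)+F_2(u,u)=0 .
\end{equation}
If $Q$ is $N$ or one of the $F_j$, and the $v_l$ are band-limited, then
\begin{equation}\label{Multilinear}
\|Q(v_1,\dots,v_j)\|_{L^q}+|Q(v_1,\dots,v_j)|_q\lesssim\prod_l|v_l|_{p_l}
\end{equation}
whenever $2\le q,p_l<\infty$ and $\sum1/p_l\ge1/q$. Moreover $N((\eta,0),(\eta,0))=(n,0)$, where
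\begin{equation}\label{NormalData}
\hat n(\xi)=|\xi|\int b(\xi',\xi-\xi')\hat\eta(\xi')\hat\eta(\xi-\xi')\,d\xi' .
\end{equation}
The symbol $b$ is smooth, with uniformly bounded derivatives, on each region where $\xi$, $\xi'$ and $\xi-\xi'$ have fixed signs.
\end{lemma}

\begin{proof}
Let $J\nabla H=(\delta H/\delta\psi,-\delta H/\delta\eta)$. Then $F_2(u,u)=J\nabla H_3$, where
\[
H_3=\frac12\int\eta\big(\psi_x^2-(|D|\psi)^2\big)dx=-\frac1{4\pi^2}\int_{\xi_1\xi_2>0}k_1k_2\,\hat\psi(\xi_1)\hat\psi(\xi_2)\hat\eta(\xi_3)\,d\xi_1d\xi_2 .
\]
Here $\xi_3=-\xi_1-\xi_2$ and $k_j=|\xi_j|$, so $k_3=k_1+k_2$. If $S$ is a cubic functional whose derivative along the linear flow is $H_3$, then $N(u,u)=-J\nabla S(u)$ satisfies \eqref{Homological}. We define $S$ by the same integral as $H_3$, with the integrand replaced by
\[
c_0k_1k_2k_3\,\hat\psi\hat\psi\hat\psi+c_1k_1\,\hat\psi\hat\eta\hat\eta+c_2k_2\,\hat\eta\hat\psi\hat\eta+c_3k_3\,\hat\eta\hat\eta\hat\psi .
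\]
In each product the three factors are evaluated at $\xi_1,\xi_2,\xi_3$, in this order. With $\omega_j=\omega(\xi_j)$, the condition on $S$ becomes the linear system
\[
c_2+c_3=\omega_1^2c_0,\qquad c_1+c_3=\omega_2^2c_0,\qquad c_1+c_2=\omega_3^2c_0+1,\qquad\sum_{j=1}^3\omega_j^2c_j=0 .
\]
Let $d=\omega_3^2-\omega_1^2-\omega_2^2=3\eps^2k_1k_2k_3$. The solution is
\begin{gather*}
c_0=\frac d{4\omega_1^2\omega_2^2-d^2}=\frac{3\eps^2k_3}{4(1+\eps^2k_1^2)(1+\eps^2k_2^2)-9\eps^4k_1k_2k_3^2},\\
c_3=-\tfrac12(1+dc_0),\qquad c_1=\omega_2^2c_0-c_3,\qquad c_2=\omega_1^2c_0-c_3 .
\end{gather*}
For small $\eps$, these are smooth functions of $(k_1,k_2)$ on any fixed square, with uniform bounds. This gives \eqref{NormalData}.

It also shows that $N$ is built from projections onto half-lines, factors $|D|$, and bilinear operators with integrable kernels. By Lemma \ref{t:DN}, each $F_j$ is built from products, $\partial_x$ and $|D|$. In both cases $\psi$ occurs only with a derivative on it. Hence \eqref{Multilinear} follows from the inequalities of Bernstein and H\"older and the $L^p$ boundedness of the Hilbert transform.
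\end{proof}

\subsection{Construction of the approximate solution}
For $2\le j\le K$, define $u_j=(\eta_j,\psi_j)$ recursively by
\[
\partial_tu_j=F_1u_j+\sum_{i\ge2}\ \sum_{j_1+\dots+j_i=j}F_i(u_{j_1},\dots,u_{j_i}),
\]
with $u_2(0)=-N(u_1(0),u_1(0))$ and $u_j(0)=0$ for $j\ge3$. The Fourier transform of $u_j$ is supported in $[-4j,4j]$. Set
\[
\ua=\sum_{j=1}^Ku_j,\qquad\fn(t)=|u_1(t)|_6^2+\sum_{j=2}^K|u_j(t)|_6 .
\]

\begin{proposition}\label{t:Approx}
The following hold.
\begin{enumerate}
\item On $I$ we have $|\ua|_2+|\partial_t\ua|_2\lesssim\eps$ and $\|\partial_t\ua-F(\ua)\|_{H^3}\lesssim\eps^{K/2}$.
\item $\int_I\fn(t)\,dt\lessapprox\theta^{4/3}$.
\item $\ua(0)=(\ea_0,0)$, with $\|(\ea_0)^\eps\|_{X^{2s}}\lessapprox h$. Moreover $(x\partial_x)^j\ea_0\in L^1\cap H^\infty$ for $j\le m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde u_j=u_j+\sum_{j_1+j_2=j}N(u_{j_1},u_{j_2})$. By \eqref{Homological}, $(\partial_t-F_1)\tilde u_j$ is a sum of $i$-linear expressions in $u_{j_1},\dots,u_{j_i}$, with $i\ge3$ and $j_1+\dots+j_i=j$. These expressions obey \eqref{Multilinear}. In particular $\tilde u_2=0$, that is, $u_2=-N(u_1,u_1)$.

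Let $\|u\|_Y=\sup_I|u|_2+(\int_I|u|_6^6\,dt)^{1/6}$. By \eqref{Multilinear}, $\|N(u,v)\|_Y\lesssim\|u\|_Y\|v\|_Y$. In an $i$-linear term we put three factors in $L^6_{t,x}$ and the others in $L^\infty_tL^2_x$. The Strichartz estimate of Lemma \ref{t:Strichartz} then gives
\begin{equation}\label{Recursion}
\|u_j\|_Y\lesssim\sum_{j_1+j_2=j}\|u_{j_1}\|_Y\|u_{j_2}\|_Y+(\rho T)^{\frac12}\sum_{i\ge3}\ \sum_{j_1+\dots+j_i=j}\ \prod_{l=1}^i\|u_{j_l}\|_Y .
\end{equation}
Put $A=\rho^3\theta$ and $\varkappa=\rho^7\theta$. Then $\|u_1\|_Y\lesssim A$, $A^2(\rho T)^{1/2}\le\varkappa$ and $A\le\varkappa^{1/2}$. By induction,
\begin{equation}\label{AllOrders}
\|u_j\|_Y\lesssim A\varkappa^{\frac{j-1}2}.
\end{equation}
The error $\partial_t\ua-F(\ua)$ consists of terms with $j_1+\dots+j_i>K$, together with the Taylor remainder of $F$ of order $K+1$. Since $A\le\varkappa\le\eps$, part (1) follows from \eqref{AllOrders} and Lemma \ref{t:DN}.

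For (2) we improve the bounds for the first terms. We have $|u_2|_6\lesssim|u_1|_6^2$ and $\|u_2\|_Y\lessapprox\theta^2$. By \eqref{Decay}, the source term for $\tilde u_3$ has norm $|\cdot|_2$ bounded by $|u_1|_6^3\lessapprox\theta^3\langle t\rangle^{-1}$. Hence $\|u_3\|_Y\lessapprox\theta^3$. Then \eqref{Recursion} gives $\|u_4\|_Y\lessapprox\theta^3$, and \eqref{AllOrders} gives the same bound for $j\ge5$. Therefore
\[
\int_I\fn\,dt\lessapprox\theta^2T^{\frac13}+\theta^3T^{\frac56}=2\theta^{\frac43}.
\]

For (3), note that $\ea_0=\eta^\flat+\eta_2(0)$ and that $\widehat{\eta^\flat}$ vanishes near the origin. By \eqref{NormalData}, the functions $(\xi\partial_\xi)^j\widehat{\ea_0}$, $j\le m$, are Lipschitz and supported in $[-8,8]$, and they are $\lessapprox\theta$. This gives the last assertion. The Fourier transform of $(\ea_0)^\eps$ is $\eps^{-2}\widehat{\ea_0}(\xi/\eps)$. So its $X^{2s}$ norm is $\lessapprox\eps^{-2}\theta\eps^\beta=h$.
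\end{proof}

\section{Estimate for the linearized equations}\label{s:Linear}
In this section $u\in C([0,t_1];\H^s)$ is a solution of $u_t=F(u)$, with $t_1\le\rho T$, and $w=(w_1,w_2)=u-\ua$. We reduce the equation for $w$ to a scalar equation with a skew-adjoint generator. The reduction is valid when $w$ has size
\begin{equation}\label{DeltaXi}
\delta:=\eps^s\rho^{-\frac s2}\qquad\text{and is negligible at frequencies above}\qquad\Xi:=\eps^{-2}\rho .
\end{equation}
We write $P_{\ge\Xi}$ and $P_{<\Xi}$ for the sharp projections onto $|\xi|\ge\Xi$ and $|\xi|<\Xi$.

\subsection{The action variable}
Evaluate the following quantities at $(\eta,\psi)=\ua$:
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\quad V=\psi_x-B\eta_x,\quad a=1+B_t+VB_x,\quad\mu=(1+\eta_x^2)^{-\frac32},\quad G=G(\eta).
\]
As in \cite{L,ABZ}, we use the good unknowns $f=w_1$ and $r=w_2-Bw_1$. By \eqref{Shape},
\[
F'(\ua)w=\big(Gr-\partial_x(Vf),\ -f+\eps^2\partial_x(\mu f_x)-V\partial_xw_2+BGr-BV_xf\big).
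\]
Substituting $w_2=r+Bf$, we obtain
\begin{equation}\label{e:Lin}
\left\{
\begin{aligned}
&f_t=Gr-\partial_x(Vf)+\mathcal R_1,\\
&r_t=-Vr_x-af+\eps^2\partial_x(\mu f_x)+\mathcal R_2 .
\end{aligned}
\right.
\end{equation}
The source $\mathcal R$ contains the error of $\ua$ and the terms that are at least quadratic in $w$.

We now replace $B,V,a,\mu,G$ by their Taylor polynomials of degree $K$ in $(\ua,\partial_t\ua)$, and we keep the same names. We do this in the definition of $r$ as well. By Lemma \ref{t:DN} and Proposition \ref{t:Approx}, the changes are $O(\eps^K)$, and we move them into $\mathcal R$. Thus \eqref{e:Lin} holds with band-limited coefficients, and
\begin{equation}\label{RBound}
\|\mathcal R\|_{H^1}\lesssim\|w\|_{H^6}^2+\eps^{K/2}\qquad\text{whenever }\|w\|_{H^6}\le\eps .
\end{equation}
The parts of $V$ and $a-1$ that are linear in $u_1$ are $V_1$ and $a_1$. By the argument for \eqref{Multilinear} and Bernstein's inequality,
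\begin{equation}\label{CoeffBound}
\|V-V_1\|_{L^\infty}+\|a-1-a_1\|_{L^\infty}+\|\mu-1\|_{L^\infty}+\|\ea-\eta_1\|_{L^\infty}+\|\ea\|_{L^\infty}^2\lesssim\fn(t).
\end{equation}

To avoid a singularity at $\xi=0$, we introduce the symbols
\[
\ell=(\xi^2+\eps^{20})^{\frac12},\qquad\Lambda=\Big(\frac{1+\eps^2\xi^2}\ell\Big)^{\frac12},\qquad\tom=\ell\Lambda .
\]
We use the same letters for the corresponding Fourier multipliers. They satisfy
\begin{equation}\label{LambdaBounds}
\Lambda\tom=1+\eps^2\xi^2,\qquad|\Lambda'|\lesssim\frac\Lambda\ell,\qquad\Lambda^{-1}\lesssim\min\{\ell^{\frac12},\eps^{-1}\ell^{-\frac12}\}\le\eps^{-\frac12}.
\end{equation}
The \emph{action variable} is
\[
z=\frac1{\sqrt2}\big(\Lambda^{\frac12}f+i\Lambda^{-\frac12}r\big).
\]
With $G_1$ as in Lemma \ref{t:DN}, define the real operators
\[
\cT=\Lambda^{\frac12}\partial_xV_1\Lambda^{-\frac12},\qquad\cM=\Lambda^{-\frac12}a_1\Lambda^{-\frac12},\qquad\Gamma=\Lambda^{\frac12}G_1(\eta_1)\Lambda^{\frac12}.
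\]
These are compositions of operators; for instance, $\partial_xV_1$ here means $v\mapsto\partial_x(V_1v)$. The last two operators are self-adjoint. Set
\[
\cA=\tfrac12(\cT^*-\cT)-\tfrac i2(\Gamma+\cM),\qquad\cB=-\tfrac12(\cT+\cT^*)+\tfrac i2(\Gamma-\cM),\qquad\cL=\partial_t+i\tom-\cA .
\]
The operator $\cA$ is skew-adjoint. It contains the resonant interactions responsible for the growth. By \eqref{LambdaBounds} and Lemmas \ref{t:DN} and \ref{t:Blocks},
\begin{equation}\label{ABBound}
\|\mathcal O\langle D\rangle^{-1}\|+\|\langle D\rangle^{-1}\mathcal O\|\lesssim\fp(t),\qquad\mathcal O\in\{\cA,\cB\}.
\end{equation}

\begin{proposition}\label{t:Reduction}
Let $s\ge s_0$, and suppose that on $[0,t_1]$
\begin{equation}\label{Bootstrap}
\|z\|\le4\delta,\qquad\|P_{\ge\Xi}z\|_{H^7}\le\eps^{10}\delta .
\end{equation}
Then there is a function $\tilde z\in C([0,t_1];H^2)\cap C^1([0,t_1];L^2)$ such that
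\begin{equation}\label{ReducedEq}
\sup_{[0,t_1]}\|\tilde z-z\|+\int_0^{t_1}\|\cL\tilde z\|\,dt\lessapprox\eps^{\frac12}\delta .
\end{equation}
\end{proposition}

The proof occupies the next two subsections.

\subsection{The perturbative terms}
Write $z=z_1+iz_2$ with $z_1,z_2$ real. Then $f=\sqrt2\Lambda^{-1/2}z_1$ and $r=\sqrt2\Lambda^{1/2}z_2$. The terms of \eqref{e:Lin} that are linear in $u_1$ contribute
\[
-\cT z_1+\Gamma z_2+i(\cT^*z_2-\cM z_1)=\cA z+\cB\bar z
\]
to $z_t$. We may therefore write
\begin{equation}\label{zEq}
\cL z=\cB\bar z+\mathcal G,
\end{equation}
and we claim that
\begin{equation}\label{GBound}
\int_0^{t_1}\|\mathcal G\|\,dt\lessapprox\eps^{\frac12}\delta .
\end{equation}
There are three kinds of terms in $\mathcal G$.

\emph{(i) The source $\mathcal R$.} By \eqref{Bootstrap}, $\|w\|_{H^6}\lesssim\eps^{-C}\delta$. Also $\eps^{K/2}\le\delta^2$. By \eqref{RBound}, the contribution to $\|\mathcal G\|$ is $O(\eps^{-C}\delta^2)$. This is at most $\eps^{10}\delta$ if $s_0$ is large.

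\emph{(ii) The replacement of $|D|$ by $\ell$.} This term is $\Lambda(|D|-\ell)z_2$. Since $0\le\ell-|\xi|\le\eps^{20}/\ell$, its norm is $O(\eps^5\delta)$. As $t_1\le\eps^{-4}$, the terms (i) and (ii) are acceptable.

\emph{(iii) The coefficients in \eqref{CoeffBound}.} We apply Lemma \ref{t:Blocks} and \eqref{LambdaBounds}. The terms with $V-V_1$, $a-1-a_1$ and $\mu-1$ give the weights $\langle\xi\rangle$, $\langle\xi\rangle^{1/2}$ and $\eps\langle\xi\rangle^{3/2}$, respectively. By Lemma \ref{t:DN}(2), the operator $\Lambda^{1/2}(G-|D|-G_1(\eta_1))\Lambda^{1/2}$ has norm $O(\fn)$. Together these terms are bounded by
\[
\fn(t)\big(\|z\|_{H^1}+\eps\|z\|_{H^{3/2}}\big)\lessapprox\fn(t)\,\eps^{-2}\delta,
\]
where we used \eqref{Bootstrap}. Finally,
\[
\eps^{-2}\int_I\fn\,dt\lessapprox\eps^{-2}\theta^{\frac43}=\eps^{\frac23}h^{-\frac43}\le\eps^{\frac12}.
\]
This proves \eqref{GBound}.

\subsection{Normal form analysis for the conjugate term}
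It remains to remove $\cB\bar z$. On the Fourier side, $\cB$ has a kernel of the form
\[
\sum_\pm b_\pm(\xi,\xi')\,e^{\pm it\omega(\xi-\xi')}\,\widehat{\eta^\flat}(\xi-\xi'),
\]
which is supported where $|\xi-\xi'|\le4$. Let
\begin{equation}\label{QDef}
q=\Lambda^{\frac12}(\xi)/\Lambda^{\frac12}(\xi').
\end{equation}
Apart from bounded factors that depend on $\xi-\xi'$, the symbols of $\cT+\cT^*$, $\cM$ and $\Gamma$ are, respectively,
\[
\xi q-\xi'/q,\qquad\Lambda^{-\frac12}(\xi)\Lambda^{-\frac12}(\xi'),\qquad(\xi\xi'-|\xi||\xi'|)\Lambda^{\frac12}(\xi)\Lambda^{\frac12}(\xi').
\]
The relevant phases are
\[
\Psi_\pm=\tom(\xi)+\tom(\xi')\pm\omega(\xi-\xi').
\]

\emph{Low frequencies.} Let $|\xi|\le|\xi'|\le100$; the opposite order is symmetric. Here $\Lambda\approx\ell^{-1/2}$, so $|b_\pm|\lesssim\ell(\xi)^{1/4}$. For small $\eps$ we have $\omega'(k)\le\frac35k^{-1/2}$ on $(0,200]$. Hence
\[
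\omega(\xi-\xi')\le\omega(|\xi|+|\xi'|)\le\omega(\xi')+\tfrac35|\xi|^{\frac12},
\]
and so $\Psi_\pm\ge\frac25\ell(\xi)^{1/2}$. It follows that $|b_\pm/\Psi_\pm|\lesssim|\xi|^{-1/4}$, which is square integrable on this region.

\emph{High frequencies.} Let $|\xi|\ge50$. Then $q=1+O(|\xi|^{-1})$, and the symbol of $\Gamma$ vanishes. Hence $|b_\pm|\lesssim1+\Lambda^{-1}(\xi)$, while $\Psi_\pm\gtrsim\tom(\xi)$. By \eqref{LambdaBounds},
\[
|\xi|\,\Big|\frac{b_\pm}{\Psi_\pm}\Big|\lesssim\Lambda^{-1}(\xi)+\frac{|\xi|}{1+\eps^2\xi^2}\lesssim\eps^{-1}.
\]

Let $\cC(t)$ be the operator obtained from $\cB(t)$ by replacing $b_\pm$ with $b_\pm/(i\Psi_\pm)$. Then
\[
\partial_t\cC+i\tom\cC+i\cC\tom=\cB .
\]
Recall that $|\widehat{\eta^\flat}|\lessapprox\theta$. Using the Hilbert-Schmidt norm at low frequencies and Schur's test at high frequencies, we get
\begin{equation}\label{CBound}
\|\langle D\rangle\cC\|+\|\cC\langle D\rangle\|\lessapprox\eps^{-1}\theta\le\eps^{\frac12}.
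\end{equation}
Set $\tilde z=z-\cC\bar z$. From \eqref{zEq},
\[
\cL\tilde z=\cA\cC\bar z-\cC\,\overline{(\cA z+\cB\bar z)}+\mathcal G-\cC\bar{\mathcal G}.
\]
By \eqref{ABBound} and \eqref{CBound}, the first two terms are $\lessapprox\eps^{1/2}\fp(t)\delta$ in $L^2$. Moreover $\int_I\fp\,dt\lessapprox\theta T^{1/2}=1$. Together with \eqref{GBound}, this proves Proposition \ref{t:Reduction}.\qed

\section{The trapped capillary wave}\label{s:Beam}
We now construct an approximate solution of $\cL v=0$ whose frequency increases by a factor comparable to $\rho^2$.

\begin{proposition}\label{t:Beam}
There is a function $v\in C(I;H^\infty)$, piecewise $C^1$ in time, with the following properties.
\begin{enumerate}
\item $\|v(t)\|=1+O(h^{1/2})$ and $\int_I\|\cL v\|\,dt\lessapprox h^{1/2}$.
\item $\|\partial_xv(0)\|\lesssim\eps^{-2}$ and $\|xv(0)\|\lesssim\eps^{-C}$.
\item $\|P_{<\Xi}v(\rho T)\|\lesssim\eps$.
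\end{enumerate}
\end{proposition}

On $[T,\rho T]$ the function $v$ is an explicit beam that follows the curve $x_c$. On $[0,T]$ it is obtained by solving $\cL v=0$ backward in time.

\subsection{Construction of the beam}
For $\xi\gtrsim\eps^{-2}$ we have $\tom(\xi)=\eps\xi^{3/2}(1+O(\eps^2))$, and the error keeps its size under $\xi\partial_\xi$. For $t\in[T,\rho T]$, define the frequency $k(t)$ in this range by
\begin{equation}\label{kDef}
\tom'(k)=\dot x_c-\frac{4\tau}T\cos\varphi .
\end{equation}
By \eqref{Crest},
\begin{equation}\label{kBounds}
k=\frac{4\tau^2}{9\eps^2}(1+O(\eps^2)),\qquad\dot k=\frac{2k}t(1+O(\eps^2)),\qquad\tom''(k)=\frac{9\eps^2}{8\tau}(1+O(\eps^2)).
\end{equation}
In the accelerating frame, the packet feels the potential
\[
W(Y)=\cos(Y+\varphi)-\cos\varphi+\frac Y2 .
\]
Our choice of $\varphi$ gives $W(0)=W'(0)=0$ and $W''(0)=\frac{\sqrt3}2>0$. Consider the operator
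\[
\mathcal K_\nu=\frac9{16}D_Z^2+\frac{16}9\nu^{-2}W(\nu Z),\qquad0<\nu\le1 .
\]

\begin{lemma}\label{t:Quasimode}
For each integer $n$ there are polynomials $\Phi_\nu=\sum_{j\le n}\nu^j\Phi_j$ and $\lambda_\nu=\sum_{j\le n}\nu^j\lambda_j$, with $\Phi_j$ Schwartz and $\lambda_j$ real, such that
\[
\|\Phi_0\|=1,\qquad\|(\mathcal K_\nu-\lambda_\nu)\Phi_\nu\|\lesssim\nu^{n+1}.
\]
\end{lemma}

\begin{proof}
By Taylor's formula, $\mathcal K_\nu=\mathcal K_0+\sum_{j=1}^n\nu^jd_jZ^{j+2}+O(\nu^{n+1}|Z|^{n+3})$ for all $Z$. Here the $d_j$ are real, and $\mathcal K_0$ is a harmonic oscillator. Let $\Phi_0$ and $\lambda_0$ be its normalized ground state and lowest eigenvalue. We solve successively
\[
(\mathcal K_0-\lambda_0)\Phi_j=\sum_{l=1}^j(\lambda_l-d_lZ^{l+2})\Phi_{j-l}.
\]
At each step we choose $\lambda_j$ so that the right side is orthogonal to $\Phi_0$. The right side is a finite combination of Hermite functions, and so is $\Phi_j$.
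\end{proof}

Fix $n\ge8/\beta$. Put $y=x-x_c(t)$, $\nu=h^{1/2}\tau^{-2}$ and $\alpha=16/(9\eps^2T)$. For $t\in[T,\rho T]$, define
\begin{equation}\label{BeamDef}
v=e^{i\Theta(t)+ik(t)y}\phi(t,y),\qquad\phi=e^{i\alpha y^2/2}\,h^{-\frac14}\,\Phi_\nu(h^{-\frac12}y),
\end{equation}
where the real phase $\Theta$ is chosen below. Then $\|v\|=1+O(h^{1/2})$. Since $\alpha h\lesssim\eps^2/h\le h^{1/2}$, we have
\begin{equation}\label{phiBounds}
\|y^jD^l\phi\|\lesssim h^{\frac{j-l}2}\quad(j,l\ge0),\qquad\|\partial_t\phi\|\lesssim h^{\frac12}T^{-1}.
\end{equation}
Because $h$ is a positive power of $\eps$, the part of $\phi$ in $|y|\ge1$ and the part of $\hat\phi$ in $|\xi|\ge\eps^{-1}$ are smaller than any power of $\eps$. This is true with any polynomial weights and any number of derivatives. We discard these parts without further comment. Since $k(\rho T)\ge2\Xi$, part (3) of the proposition follows.

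\subsection{The error of the beam}
We write $\simeq$ for equality up to an error that is $\lessapprox h^{1/2}/T$ in $L^2$. Our goal is $\cL v\simeq0$ on $[T,\rho T]$.

We first simplify $\cA v$. The operator $\Gamma$ acts only on frequencies $|\xi|\le4$, so $\Gamma v\simeq0$. With $q$ as in \eqref{QDef}, the symbols of $\cT-\cT^*$ and of $\partial_xV_1+V_1\partial_x$ differ by $i\hat V_1(\xi-\xi')$ times
\[
\xi(q-1)+\xi'(q^{-1}-1)=(q-1)(\xi-\xi'/q)=O(|\xi|^{-1}).
\]
On frequencies $|\xi|\gtrsim\eps^{-2}$, this difference has norm $\lessapprox\eps^2\theta=h/T$, by Schur's test. Near $\xi=k$ we have $\Lambda^{-1/2}(k)\lesssim1$ and $\Lambda^{-1/2}(\xi)=\Lambda^{-1/2}(k)+O(\eps^2|\xi-k|)$. Also $\|a_1\|_{W^{1,\infty}}\lessapprox T^{-1}$ for $t\ge T$. Hence \eqref{phiBounds} gives
\[
i\cA v\simeq\tfrac12(V_1D+DV_1)v+\tfrac12\Lambda^{-1}(k)\,a_1(t,x_c)\,v .
\]
We substitute \eqref{BeamDef} and use $\partial_t\phi\simeq0$. This gives
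\begin{equation}\label{BeamEq}
-ie^{-i\Theta-iky}\cL v\simeq\Big(\dot\Theta-k\dot x_c+\frac{a_1(t,x_c)}{2\Lambda(k)}\Big)\phi+\mathcal S\phi,
\end{equation}
where
\[
\mathcal S=\tom(k+D)-\dot x_cD+\tfrac12(V_1D+DV_1)+kV_1+\dot ky .
\]
We expand the terms of $\mathcal S$ one at a time.

\emph{The dispersion.} Near $k$ we have $|\tom'''|\lesssim\eps^4$, and $\eps^4h^{-3/2}=h^{1/2}/T$. By \eqref{kBounds},
\[
\tom(k+D)\phi\simeq\Big(\tom(k)+\tom'(k)D+\frac{9\eps^2}{16\tau}D^2\Big)\phi .
\]

\emph{The transport.} By \eqref{CrestProfile} and $\sin\varphi=\frac12$, we have $V_1=\frac{4\tau}T\cos\varphi-\frac2ty+e(y)$ on $|y|\le1$, with
\[
|e|\lessapprox T^{-1}(\eps^2+y^2),\qquad|e'|\lessapprox T^{-1}(\eps^2+|y|).
\]
Therefore
\[
\tfrac12(V_1D+DV_1)\phi\simeq\Big(\frac{4\tau}T\cos\varphi\,D-\frac1t(yD+Dy)\Big)\phi .
\]

\emph{The potential.} By \eqref{CrestProfile} and \eqref{kBounds}, on $|y|\le1$,
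\[
kV_1+\dot ky=kV_1(t,x_c)+\frac{16\tau^3}{9\eps^2T}W(\tau^{-2}y)+O(\rho^CT^{-1}|y|).
\]
The last term is acceptable by \eqref{phiBounds}.

The constant multiples of $D$ cancel by \eqref{kDef}. By the choice of $\alpha$,
\[
\frac{9\eps^2}{16\tau}D^2-\frac1t(yD+Dy)=\frac{9\eps^2}{16\tau}(D-\alpha y)^2-\frac{\alpha y^2}t,
\]
and $t^{-1}\alpha y^2\phi\simeq0$. The factor $e^{i\alpha y^2/2}$ conjugates $D-\alpha y$ to $D$. In the variable $Z=h^{-1/2}y$,
\[
\frac{9\eps^2}{16\tau}D_y^2+\frac{16\tau^3}{9\eps^2T}W(\tau^{-2}y)=\frac{\eps^2}{h\tau}\,\mathcal K_\nu .
\]
Since $h^{n/2}\le\eps^2$, we have $\eps^2h^{-1}\nu^{n+1}\le h^{1/2}/T$. Lemma \ref{t:Quasimode} now gives
\[
\mathcal S\phi\simeq\Big(\tom(k)+kV_1(t,x_c)+\frac{\eps^2}{h\tau}\lambda_\nu\Big)\phi .
\]
Thus the right side of \eqref{BeamEq} is, up to an acceptable error, $\phi$ times the sum of $\dot\Theta$ and a real function of $t$. We choose $\Theta$ so that this sum vanishes. Then $\cL v\simeq0$, and $\int_T^{\rho T}\|\cL v\|\,dt\lessapprox h^{1/2}$.

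\subsection{Continuation to the initial time}
On $[0,T]$, let $v$ solve $\cL v=0$ with the value \eqref{BeamDef} at $t=T$. This is a linear equation with a skew-adjoint generator, and $\cA$ is of first order with smooth coefficients. It has a solution in $C([0,T];H^\infty)$, and $\|v\|$ is constant. This completes the proof of (1).

The commutator $[\partial_x,\cA]$ is obtained from $\cA$ by differentiating the coefficients. By Lemma \ref{t:Blocks} and \eqref{LambdaBounds},
\[
\Big|\frac d{dt}\|\partial_xv\|\Big|\lesssim\|\partial_xV_1\|_{L^\infty}\|v\|_{H^1}+\eps^{-\frac12}\fp(t)\|v\| .
\]
By \eqref{Decay}, $\int_0^T\|\partial_xV_1\|_{L^\infty}dt\lesssim\theta T^{1/2}=1$, with no loss in $\rho$. Since $\|\partial_xv(T)\|\lesssim\eps^{-2}$, Gronwall's inequality gives $\|v\|_{H^1}\lesssim\eps^{-2}$ on $[0,T]$.

For the weight we use $[x,p(D)]=ip'(D)$. All the multipliers in $\tom$ and $\cA$ are locally Lipschitz, with bounds that are polynomial in $\eps^{-1}$. For $\Gamma$ we may first insert cutoffs to bounded frequencies. Hence
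\[
\Big|\frac d{dt}\|xv\|\Big|\lesssim\eps^{-C}\|v\|_{H^1}.
\]
Since $\|xv(T)\|\lesssim\eps^{-C}$, this proves (2). The proof of Proposition \ref{t:Beam} is complete.\qed

\section{The proof of the main results}\label{s:Proof}

\begin{proof}[Proof of Theorem \ref{t:Main}]
The proof has three steps. We take $c=\frac18\min\{\gamma,\beta\}$.

\textbf{(1) The initial data.} Let $v$ be as in Proposition \ref{t:Beam}. After multiplying $v$ by $i$ if necessary, we may assume that $v_R:=\operatorname{Re}v(0)$ has norm at least $\frac23$. By Proposition \ref{t:Beam}(2), there are a constant $C_0$ independent of $\eps$ and a length $L_0\lesssim\eps^{-C}$ such that the real function
\[
z^\sharp=\delta\,\chi(\eps^2D/C_0)\big[\mathbf 1_{|x|\le L_0}v_R\big]
\]
satisfies $\|z^\sharp-\delta v_R\|\le\delta/10$. In particular,
\begin{equation}\label{Pairing}
\|z^\sharp\|\le\tfrac32\delta,\qquad\operatorname{Re}\langle z^\sharp,v(0)\rangle\ge\tfrac13\delta .
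\end{equation}
Let $\eta^\sharp=\sqrt2\Lambda^{-1/2}z^\sharp$. Its Fourier transform is smooth and supported in $|\xi|\le2C_0\eps^{-2}$. Its derivatives of order at most $m$ are $O(\eps^{-C}\delta)$. After the scaling \eqref{Scaling}, the frequencies are $O(\eps^{-1})$. So, for $s_0$ large,
\[
\|(\eta^\sharp)^\eps\|_{X^{(1+c)s}}\lesssim\eps^{-C}\eps^{-(1+c)s}\delta\le\eps^{-C}\rho^{-\frac s4}\le\eps .
\]

The functions $(x\partial_x)^j(\ea_0+\eta^\sharp)$, $j\le m$, belong to $L^1\cap H^\infty$. Moreover $L^1\cap L^2\subset\dot H^{\beta-1/2}$. Multiplying by a wide cutoff, we find $\tilde\eta_0\in C_c^\infty$ such that $e_0=\tilde\eta_0-\ea_0-\eta^\sharp$ satisfies
\[
\|\Lambda^{\frac12}e_0\|+\|e_0^\eps\|_{X^{(1+c)s}}\le\delta^2 .
\]
Let $u$ be the solution of $u_t=F(u)$ with data $(\tilde\eta_0,0)$. Then $u^\eps$ solves \eqref{e:WW} with data $(\eta_0,0)$, where $\eta_0=\tilde\eta_0^\eps$. By Proposition \ref{t:Approx}(3),
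\[
\|\eta_0\|_{X^{(1+c)s}}\lesssim h^{\frac34}\le\eps^{2c}.
\]
At $t=0$ we have $B=0$ and $w_2=0$. Hence $\|z(0)-z^\sharp\|\le\delta^2$.

\textbf{(2) Consequences of a bound on the Sobolev norm.} Suppose, for a contradiction, that
\begin{equation}\label{Hypothesis}
\|u^\eps(t)\|_s<\rho^{\frac s4}
\end{equation}
at all times $t\le\eps^{-1/2}\rho T$ at which the solution exists. By Theorem \ref{t:Local} and the remark after it, $u$ then exists on all of $I$. Undoing the scaling in \eqref{Hypothesis} gives
\[
\|P_{\ge\Xi/2}\,u\|_{H^8}\lesssim\eps^{-C}(\eps\Xi)^{-s}\rho^{\frac s4}=\eps^{-C}\rho^{-\frac s4}\delta .
\]
Both $\ua$ and $B$ are band-limited. So, for $s_0$ large, the second bound in \eqref{Bootstrap} holds on all of $I$.

The first bound in \eqref{Bootstrap} holds near $t=0$. On any interval $[0,t_1]$ where it holds, Proposition \ref{t:Reduction} applies. Since $i\tom-\cA$ is skew-adjoint,
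\[
\|\tilde z(t)\|\le\|\tilde z(0)\|+\int_0^t\|\cL\tilde z\|\,dt' ,
\]
and therefore $\|z\|\le2\delta$ on $[0,t_1]$. By continuity, \eqref{Bootstrap} and \eqref{ReducedEq} hold with $t_1=\rho T$.

\textbf{(3) The contradiction.} Using skew-adjointness once more,
\[
\frac d{dt}\langle\tilde z,v\rangle=\langle\cL\tilde z,v\rangle+\langle\tilde z,\cL v\rangle .
\]
By \eqref{ReducedEq} and Proposition \ref{t:Beam}(1),
\[
\big|\langle z,v\rangle(\rho T)-\langle z,v\rangle(0)\big|\lesssim h^{\frac14}\delta .
\]
With \eqref{Pairing}, this gives $|\langle z,v\rangle(\rho T)|\ge\delta/4$ for small $\eps$. On the other hand, at $t=\rho T$, \eqref{Bootstrap} and Proposition \ref{t:Beam}(3) give
\[
|\langle z,v\rangle|\le\|P_{\ge\Xi}z\|\,\|v\|+\|z\|\,\|P_{<\Xi}v\|\lesssim\eps\delta .
\]
This is a contradiction.

Hence \eqref{Hypothesis} fails at some time $t_*\le\eps^{-9/2}$ in the interval of existence. At that time $\|u^\eps(t_*)\|_s\ge\eps^{-\gamma s/4}\ge\eps^{-2cs}$. The room left in the exponents absorbs all constants, including those from the change of units.
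\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Generic}]
For $M\in\mathbb N$, let $\mathcal U_M\subset\H^s$ be the set of data whose solution is global forward in time and satisfies
\[
\|u(t)\|_s\le M\langle t\rangle^{cs/6}\qquad\text{for all }t\ge0 .
\]
By Baire's theorem, it suffices to show that each $\mathcal U_M$ is closed and has empty interior.

\textbf{(1) $\mathcal U_M$ is weakly sequentially closed.} Let $u^n_0\in\mathcal U_M$ converge weakly to $u_0$. On each bounded time interval, the solutions $u^n$ are bounded in $\H^s$, and $\partial_tu^n$ is bounded in $\H^{s-3/2}$. By the Arzel\`a-Ascoli theorem, a subsequence converges for every $t$, weakly in $\H^s$ and strongly in $\H^{s-1}_{loc}$.

By Lemma \ref{t:DN}(4), $G(\eta^n)\psi^n$ converges weakly to $G(\eta)\psi$. It is bounded in $H^{s-1}$, so it also converges locally uniformly. We can therefore pass to the limit in \eqref{e:WW}. The limit is a global solution with data $u_0$, and it obeys the same bound. By interpolation it is continuous in $\H^{s-1}$. By uniqueness in that class, it agrees with the maximal $\H^s$ solution. The latter is then global, by Theorem \ref{t:Local}. Thus $u_0\in\mathcal U_M$.

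\textbf{(2) $\mathcal U_M$ has empty interior.} Suppose that $\mathcal U_M$ contains the ball with center $u_*$ and radius $r_0$. Let $\|u_0\|_{\H^s}<r_0$. The set $\mathcal U_M$ is invariant under translations, so it contains $u_*(\cdot+n)+u_0$ for every $n$. These data converge weakly to $u_0$, and hence $u_0\in\mathcal U_M$.

In particular, $\mathcal U_M$ contains the data of Theorem \ref{t:Main} for all small $\eps$. This gives $\eps^{-cs}\le M\langle\eps^{-5}\rangle^{cs/6}$, which is false as $\eps\to0$.
\end{proof}

\appendix

\section{The Dirichlet-Neumann operator and related estimates}\label{s:Appendix}
The facts in this appendix are standard. We include short proofs so that the low frequency behavior is explicit.

\subsection{The Dirichlet-Neumann operator}

\begin{lemma}\label{t:DN}
\begin{enumerate}
\item Let $k\ge1$ be an integer. For small $\|\eta\|_{H^{k+2}}$ we have $G(\eta)=|D|+\sum_{j\ge1}G_j(\eta)$, where $G_j$ is homogeneous of degree $j$ and
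\[
\|G_j(\eta)\psi\|_{H^k}\le(C_k\|\eta\|_{H^{k+2}})^j\,\||D|^{\frac12}\psi\|_{H^{k+1}}.
\]
Consequently $F$ is analytic from a ball around zero in the norm $\|\cdot\|_{k+2}$ to $H^k\times H^k$, uniformly for $\eps\le1$.
\item Each $G_j(\eta)$ is a sum of compositions of $\partial_x$, $|D|$ and $j$ multiplications by $\eta$. Each composition begins and ends with $\partial_x$ or $|D|$. In particular,
\[
G_1(\eta)=-\partial_x\eta\partial_x-|D|\eta|D| .
\]
If $\hat\eta$ is supported in $[-L,L]$, then $G_j(\eta)$ annihilates all frequencies $|\xi|>jL$.
\item With $B$ and $V$ given by the formulas at the beginning of Section \ref{s:Linear}, the derivative of $G(\eta)\psi$ with respect to $\eta$ in the direction $f$ is
\begin{equation}\label{Shape}
-G(\eta)(Bf)-\partial_x(Vf).
\end{equation}
\item If $s>\frac52$ and $(\eta^n,\psi^n)\to(\eta,\psi)$ weakly in $\H^s$, then $G(\eta^n)\psi^n\to G(\eta)\psi$ as distributions.
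\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi(x,y)$, $y<0$, be the value of the potential at $(x,y+\eta(x))$. Let $\Pi$ be the orthogonal projection in $L^2(\{y<0\})$ onto the gradients of $\dot H^1$ functions that vanish at $y=0$. Then
\[
\nabla\phi-\nabla e^{y|D|}\psi\in\operatorname{Ran}\Pi,\qquad\Pi(1+A)\nabla\phi=0,\qquad A=\begin{pmatrix}0&-\eta_x\\-\eta_x&\eta_x^2\end{pmatrix}.
\]
For a test function $\zeta$,
\begin{equation}\label{WeakDN}
\langle G(\eta)\psi,\zeta\rangle=\iint_{y<0}(1+A)\nabla\phi\cdot\nabla e^{y|D|}\zeta\,dx\,dy .
\end{equation}
The first two relations give $\nabla\phi=\nabla e^{y|D|}\psi-\Pi A\nabla\phi$. The projection $\Pi$ commutes with $\langle D\rangle$. So this equation is solved by a Neumann series in $L^2_yH^{k+1}_x$, and (1) follows from \eqref{WeakDN}.

In (4), the matrices $1+A^n$ are uniformly elliptic, and they converge boundedly and pointwise. Any weak limit of $\nabla\phi^n$ therefore solves the limiting problem, whose solution is unique. We then pass to the limit in \eqref{WeakDN}.

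For (2), apply $G(\eta)$ to the trace of $e^{y|D|}\zeta$ on $y=\eta$, where $\hat\zeta$ has compact support, and compare homogeneous terms. This gives the recursion of \cite{CS}: with $G_0=|D|$,
\[
G_j=-\partial_x\frac{\eta^j}{j!}|D|^{j-1}\partial_x-\sum_{l=1}^jG_{j-l}\frac{\eta^l}{l!}|D|^l .
\]
The first assertion follows by induction. Now consider frequencies $\xi>jL$. The terms with $l<j$ vanish by induction. In the two remaining terms we may replace $|D|$ by $D$, and then they cancel. Negative frequencies are treated in the same way.

Part (3) is proved in \cite{L}; see also \cite[Section 2.3]{ABZ}.
\end{proof}

\subsection{Two linear estimates}

\begin{lemma}\label{t:Blocks}
Let $\hat b$ be supported in $[-L,L]$, and suppose that $|p_1(\xi)p_2(\xi')|\le A$ whenever $|\xi-\xi'|\le L+1$. Then
\[
\|p_1(D)\,b\,p_2(D)\|\lesssim_LA\,\|b\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Split the input into pieces whose frequencies lie in unit intervals. The bound holds for each piece, and the outputs have boundedly overlapping Fourier supports.
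\end{proof}

\begin{lemma}\label{t:Strichartz}
If $u$ is band-limited and $\eps$ is small, then
\[
\sup_I|u|_2+\Big(\int_I|u|_6^6\,dt\Big)^{\frac16}\lesssim|u(0)|_2+\int_I|(\partial_t-F_1)u|_2\,dt .
\]
\end{lemma}

\begin{proof}
In the variables $(\eta,|D|^{1/2}\psi)$, the linear group is a combination of $e^{\pm it\omega(D)}$ with bounded multipliers. At frequencies $|\xi|\approx\lambda\le L$, the kernel of $e^{\pm it\omega(D)}$ is $O(\lambda^{3/4}|t|^{-1/2})$. The $TT^*$ argument gives an $L^2\to L^6_{t,x}$ bound $O(\lambda^{1/4})$, which is summable over dyadic $\lambda\le L$. Duhamel's formula and Minkowski's inequality finish the proof.
\end{proof}

\end{document}
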